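\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\renewcommand\labelenumi{(\roman{enumi})}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\gr}{\mathrm{gr}}
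\newcommand{\ini}{\mathrm{in}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\bR}{\bar R}

\begin{document}

\title[Uniqueness of polystable limits]{The weighted Mabuchi energy in families and the uniqueness of polystable limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a one-parameter family of polarized varieties has at most one log terminal limit whose weighted Mabuchi energy is coercive modulo a torus, and that every semistable limit degenerates to it through a test configuration. The polarization is arbitrary, and the limits may be singular and have continuous groups of automorphisms. This extends uniqueness theorems of Blum--Xu for Fano varieties and of Chen--Sun and Dervan--Naumann for smooth cscK limits. In the unweighted case we also show that the central fibre of every normal model of minimal CM degree degenerates to the coercive limit.
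\end{abstract}

\maketitle

\section{Introduction}

Let $(X,L)$ be a polarized complex variety of dimension $n\geq2$ with klt singularities, and let $\T$ be a compact torus acting on $(X,L)$, with moment polytope $P$. To two smooth functions $v>0$ and $w$ on $P$, Lahdili \cite{Lah19} associated the notion of a $(v,w)$-cscK metric. These metrics are the critical points of the \emph{weighted Mabuchi energy}, which was extended to klt varieties by Boucksom--Jonsson--Trusiani \cite{BJT}. On bounded $\T$-invariant plurisubharmonic (psh) metrics $u$ on $L$, it is given by the Chen--Tian formula
\begin{equation}\label{CT}
\M_{v,w}(u)=\Ent\big(\MA_v(u)\,|\,\mu\big)+\E_v^{\theta}(u,\phi)+\E_w(u,\phi).
\end{equation}
Here $\phi$ is a reference metric, $\mu$ is an adapted measure and $\theta=-\Ric(\mu)$; the terms are recalled in Section~\ref{sec2}. The pair of constant weights $\one:=(1,\bar S)$, with $\bar S=-nK_X\cdot L^{n-1}/L^n$, gives the cscK problem. Other choices give Calabi's extremal metrics, K\"ahler--Ricci solitons and extremal Sasaki metrics.

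\begin{defn}\label{def}
Let $J$ be Aubin's functional. We say that $(X,L)$ is \emph{$(v,w)$-coercive} if there are a compact torus $\HH\supset\T$ acting on $(X,L)$ and constants $\epsilon,C>0$ such that
\[
\M_{v,w}(u)\geq\epsilon\inf_{g\in\HH^\C}J(g^*u)-C
\]
for all bounded $\HH$-invariant psh metrics $u$. We say that it is \emph{$(v,w)$-semistable} if, for some such torus $\HH$ and every $\epsilon>0$, the functional $\M_{v,w}+\epsilon J$ is bounded below on these metrics.
\end{defn}

Coercivity is the analytic form of uniform K-polystability: by Fang--Han--Xia \cite[Appendix A]{FHX}, it is equivalent on klt varieties to weighted uniform K-stability relative to the group. A smooth $X$ carrying a weighted extremal metric is coercive \cite{BDL,AJL}. Conversely, singular cscK metrics have been constructed from coercivity in \cite{PTT,PT,Liu}.

On a fixed manifold, weighted extremal metrics are unique up to automorphisms \cite{BB,Lah}. We are concerned with the uniqueness of the \emph{variety} that carries such a metric, among all the limits of a given family. Fix a smooth projective curve $C$ with a point $0$. A \emph{model} is a normal projective variety $\X$ with a flat morphism to $C$, a relatively ample $\Q$-line bundle $\LL$, and a fibrewise action of $\T$ on $(\X,\LL)$. Its fibres are denoted by $(X_t,L_t)$. The model is \emph{klt} if, over a neighbourhood of $0$, $K_\X$ is $\Q$-Cartier and the fibres are klt varieties. Two models \emph{agree off $0$} if they are equivariantly isomorphic, as polarized families, over $C\setminus\{0\}$.

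The separatedness part of Odaka's K-moduli conjecture \cite{Oda} (see \cite[Conjecture~1.1]{Hat26}) predicts that the central fibres of two such models are isomorphic when both are polystable. For Fano varieties this is a theorem of Blum--Xu \cite{BX}; see also \cite{LWX}, and \cite{HL} for soliton degenerations. For a general polarization, it is known when both central fibres are smooth and cscK, by Fujiki--Schumacher \cite{FS}, Chen--Sun \cite{CS} and Dervan--Naumann \cite{DN}. Hattori \cite{Hat} proved a stronger statement when one central fibre is specially K-stable, or is a cscK manifold with discrete automorphism group. None of these results covers singular polystable limits with an arbitrary polarization and continuous automorphisms. Our main result treats this case, for all weights.

\begin{thm}\label{thm1}
Let $(\X,\LL)$ and $(\X',\LL')$ be klt models which agree off $0$. Suppose that $(X_0,L_0)$ is $(v,w)$-coercive and that $(X_0',L_0')$ is $(v,w)$-semistable. Then $(X_0',L_0')$ admits a $\T$-equivariant test configuration whose central fibre is $(X_0,L_0)$.
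\end{thm}

Exchanging the two models gives the uniqueness of the limit.

\begin{cor}\label{cor1}
If two klt models agree off $0$ and both central fibres are $(v,w)$-coercive, then the central fibres are $\T$-equivariantly isomorphic as polarized varieties.
\end{cor}

In particular, a polarized variety has at most one $(v,w)$-coercive degeneration through $\T$-equivariant klt test configurations. Theorem~\ref{thm1} also has content when $X_0$ is smooth.

\begin{cor}\label{cor2}
Let $w$ be the product of an affine function and a positive function. Let $\X$ and $\X'$ be klt models which agree off $0$, and suppose that $X_0$ is smooth with a $(v,w)$-cscK metric in $c_1(L_0)$. If $(X_0',L_0')$ is $(v,w)$-semistable, then $X_0'$ is smooth. If it also carries a $(v,w)$-cscK metric, then it is isomorphic to $(X_0,L_0)$.
\end{cor}

The proof of Theorem~\ref{thm1} rests on Lahdili's theorem \cite{Lah} that $\M_{v,w}$ is convex along weak geodesics for \emph{every} positive weight $v$, which extends the theorem of Berman--Berndtsson \cite{BB}. The two models induce two metrics on $L_t$, and we join them by a geodesic. As in \cite{CS}, these long geodesics converge to a ray on $X_0$ when $t\to0$, and convexity bounds the energy along the ray. We identify the limit with the ray of the filtration introduced by Blum--Xu \cite[\S5]{BX}. After a further degeneration by the torus, coercivity forces the ray to come from a holomorphic vector field.

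This determines the filtration only to leading order, which is not enough to compare $X_0$ with $X_0'$. To reach the next order we use convexity a second time. We split $\M_{v,w}$ into a multiple of $\M_\one$ and another convex weighted energy, and find that neither summand can lose slope in the limit. This computes the difference of the CM degrees of the two models. A valuation-theoretic argument then shows that the filtration is \emph{exactly} that of the vector field. It replaces the Minimal Model Program used in the Fano case.

\bigskip
For unweighted energies the second model can be arbitrary. Recall the CM degree
\[
\CM(\X,\LL)=\frac1V\Big(K_{\X/C}\cdot\LL^n+\frac{\bar S}{n+1}\LL^{n+1}\Big),\qquad V=L_t^n .
\]
Odaka's CM minimization conjecture (see \cite[Conjecture 1.1]{Hat}) says that a model with K-stable central fibre is the only normal model of minimal degree. This cannot hold in the presence of automorphisms, and the next result describes what happens instead.

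\begin{thm}\label{thm2}
Let $\T=\{1\}$. Let $(\X,\LL)$ be a klt model with $\one$-coercive central fibre, and let $(\X',\LL')$ be any model which agrees with it off $0$. If $\CM(\X',\LL')\leq\CM(\X,\LL)$, then equality holds, $X_0'$ is reduced and irreducible, and $(X_0',L_0')$ admits a test configuration with central fibre $(X_0,L_0)$ and zero Donaldson--Futaki invariant. In particular, if $(X_0',L_0')$ is K-polystable, it is isomorphic to $(X_0,L_0)$.
\end{thm}

Both theorems require the uniform form of polystability for one of the limits. We make no claim about two limits which are only semistable, or only K-polystable in the classical sense.

\section{The weighted Mabuchi energy on klt varieties}\label{sec2}

We replace polarizations by multiples when convenient, rescaling the weights accordingly. Metrics are written additively, so that $|e|^2_{m\phi}=|e|^2e^{-m\phi}$ for a section $e$ of $mL$, and $dd^c\log|z|^2=\delta_0$. A smooth object on $X$ is locally the restriction of a smooth object under an embedding. Metrics and forms are $\T$-invariant. The curvature $\theta$ of a smooth metric on a linearized $\Q$-line bundle has a moment map $m_\theta$, written $m_\phi$ when $\theta=dd^c\phi$. We extend $v,w$ to smooth functions on $\mathrm{Lie}(\T)^*$ which are constant outside a compact set, with $\inf v>0$.

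Let $V=L^n$. For a smooth psh metric $\phi$ on $L$ put
\begin{align*}
\MA_v(\phi)&=V^{-1}v(m_\phi)(dd^c\phi)^n,\\
\MA_v^\theta(\phi)&=V^{-1}\big(n\,v(m_\phi)\,\theta\wedge(dd^c\phi)^{n-1}+\langle dv(m_\phi),m_\theta\rangle(dd^c\phi)^n\big).
\end{align*}
Given a second such metric $\psi$, put $\rho=\phi-\psi$ and
\[
\E_w(\phi,\psi)=\int_0^1\!\!\int_X\rho\,\MA_w(\psi+\lambda\rho)\,d\lambda,\qquad
\E_v^\theta(\phi,\psi)=\int_0^1\!\!\int_X\rho\,\MA_v^\theta(\psi+\lambda\rho)\,d\lambda .
\]
We drop the weight when it equals $1$. These functionals are cocycles, and integration by parts gives, for an invariant smooth function $f$,
\begin{equation}\label{ibp}
\int_Xf\,\big(\MA_v(\phi)-\MA_v(\psi)\big)=\E_v^{dd^cf}(\phi,\psi).
\end{equation}
Every bounded psh metric on $L$ is a decreasing limit of smooth ones \cite{CGZ}. The operator $\MA_v$ and the energies extend to bounded invariant psh metrics, continuously along decreasing sequences. The same holds for a semipositive big form on a resolution. For these facts see \cite[\S2]{Lah} and \cite[\S3]{BJT}. Aubin's functional is $J(u)=\int(u-\phi)\MA(\phi)-\E(u,\phi)$.

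A smooth metric on $K_X$, with curvature $\theta$, defines an adapted measure $\mu$, which is finite because $X$ is klt. The entropy in \eqref{CT} is
\begin{equation}\label{gibbs}
\Ent(\nu|\mu)=\int\log\frac{d\nu}{d\mu}\,d\nu=\sup_f\Big(\int f\,d\nu-\int e^{f-1}d\mu\Big),
\end{equation}
with the value $+\infty$ if $\nu$ is not absolutely continuous. For invariant measures, $f$ may be taken smooth and invariant.

For smooth $\psi$ we write $\M_{v,w}(u,\psi)=\M_{v,w}(u)-\M_{v,w}(\psi)$. By \eqref{ibp} this difference does not depend on $\phi$ or $\mu$. It is therefore preserved by the automorphisms of $(X,L)$ which commute with $\T$. Also by \eqref{ibp}, $\int\MA_{v\log v}(\phi)$ does not depend on $\phi$. Hence, on pairs of smooth metrics,
\begin{equation}\label{add}
\M_{v_1+v_2,\,w_1+w_2}=\M_{v_1,w_1}+\M_{v_2,w_2}.
\end{equation}

We need an estimate whose constant does not depend on the variety.

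\begin{lem}\label{lem-comp}
Let $\phi$ be a smooth psh metric, $\omega=dd^c\phi$, and suppose that $\pm\theta\leq A\omega$ and $|m_\theta|\leq A$. Let $u_0\leq u_1$ be psh metrics with $|u_i-\phi|\leq B$, and put $\epsilon=\E(u_1,u_0)$. Then
\[
|\E_w(u_1,u_0)|+|\E_v^\theta(u_1,u_0)|\leq C(\epsilon+\sqrt\epsilon),
\]
where $C$ depends only on $n,A,B,v,w$.
\end{lem}

\begin{proof}
By approximation we may take $u_0,u_1$ smooth. Put $\rho=u_1-u_0\geq0$ and $\omega_i=dd^cu_i$, so that $(n+1)V\epsilon=\sum_j\int\rho\,\omega_0^j\wedge\omega_1^{n-j}$. In view of the definitions, it is enough to bound $V^{-1}\int\rho\,\omega\wedge\Theta$ for $\Theta=\omega_0^j\wedge\omega_1^{n-1-j}$. With $h=u_0-\phi$ we have
\[
\int\rho\,\omega\wedge\Theta=\int\rho\,\omega_0\wedge\Theta+\int d\rho\wedge d^ch\wedge\Theta .
\]
The first term is at most $(n+1)V\epsilon$. The second is bounded by the Cauchy--Schwarz inequality, since
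\begin{gather*}
\int d\rho\wedge d^c\rho\wedge\Theta=\int\rho\,(\omega_0-\omega_1)\wedge\Theta\leq(n+1)V\epsilon,\\
\int dh\wedge d^ch\wedge\Theta=\int h\,(\omega-\omega_0)\wedge\Theta\leq2BV.\qedhere
\end{gather*}
\end{proof}

A family $(u_s)$ of metrics is a \emph{subgeodesic} if $(x,z)\mapsto u_{\mathrm{Re}\,z}(x)$ is psh. The \emph{weak geodesic} $(u_s)_{s\in[0,1]}$ joining two smooth psh metrics $\phi_0,\phi_1$ is the largest subgeodesic with these boundary values. It satisfies $|u_s-\phi_0|\leq s\sup|\phi_1-\phi_0|$, and $\E(u_s,\phi_0)$ is linear in $s$ (see \cite[\S1]{BJT}).

We now transfer Lahdili's theorem to klt varieties. The unweighted case is contained in \cite{PTT}.

\begin{prop}\label{prop-conv}
Let $(u_s)$ be the weak geodesic joining smooth psh metrics $\phi_0,\phi_1$. For all weights $v>0$ and $w$,
\[
\M_{v,w}(u_s,\phi_0)\leq s\,\M_{v,w}(\phi_1,\phi_0).
\]
\end{prop}

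\begin{proof}
Let $\pi:Y\to X$ be an equivariant log resolution. Choose on $Y$ an invariant K\"ahler form $\eta$ with a moment map and an invariant smooth volume form $\nu$, and put $\theta_Y=-\Ric(\nu)$. For $\epsilon\geq0$ let $\omega_\epsilon=\pi^*dd^c\phi_0+\epsilon\eta$. Define $\M^\epsilon$ on bounded $\omega_\epsilon$-psh functions by \eqref{CT}, with $(\nu,\theta_Y)$ in place of $(\mu,\theta)$. Let $h^\epsilon_s$ be the weak geodesic of $\omega_\epsilon$-psh functions from $0$ to $\phi_1-\phi_0$.

For $\epsilon>0$ the endpoints are K\"ahler potentials. By \cite[Theorem 1]{Lah}, the weighted Mabuchi energy of a compact K\"ahler manifold is convex along the weak geodesic joining two invariant K\"ahler potentials. No normalization of $w$ is needed, because $\E_w$ is affine along it \cite[Lemma 3]{Lah}. Thus
\begin{equation}\label{conv-eps}
\M^\epsilon(h_s^\epsilon)\leq(1-s)\M^\epsilon(0)+s\,\M^\epsilon(\phi_1-\phi_0).
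\end{equation}
As $\epsilon\downarrow0$, the right-hand side tends to its value at $\epsilon=0$. Moreover $h_s^\epsilon$ decreases to $h^0_s=u_s-\phi_0$, because the limit is a subgeodesic with the same endpoints which dominates $h^0_s$.

Let $G^\epsilon$ be the functional $\E_w$ or $\E_v^{\theta'}$ attached to $\omega_\epsilon$, where $\theta'$ is any smooth equivariant form on $Y$. For $\epsilon\leq\frac12$ the definitions give
\[
|G^\epsilon(h_s^\epsilon)-G^\epsilon(h^0_s)|\leq C\int_Y(h_s^\epsilon-h_s^0)\,(2\omega_1+dd^ch^\epsilon_s+dd^ch_s^0)^n
\]
and $|G^\epsilon(h_s^0)-G^0(h_s^0)|\leq C\epsilon$, first for smooth potentials and then by decreasing limits. The integral tends to zero by the Bedford--Taylor convergence theorem. So the energies converge, and by \eqref{ibp} the weighted Monge--Amp\`ere measures converge weakly. By \eqref{gibbs}, the inequality \eqref{conv-eps} holds for $\epsilon=0$.

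It remains to check that $\M^0-\M_{v,w}$ is constant. Write $\pi^*\mu=e^g\nu$. Then $g$ is a smooth function plus $\sum a_iq_i$, where $q_i=\log|s_{E_i}|^2$ and the divisors $E_i$ are exceptional, and $dd^cg=\theta-\theta_Y+\sum a_i[E_i]$. The two entropies differ by $\int g\,\MA_v(u)$, so we must show that
\[
\int g\,\big(\MA_v(u)-\MA_v(\phi_0)\big)=\E_v^\theta(u,\phi_0)-\E_v^{\theta_Y}(u,\phi_0).
\]
For $u$ smooth on $X$ this is the integration by parts \eqref{ibp}. The currents $[E_i]$ do not contribute, since an $(n-1,n-1)$-form pulled back from $X$ vanishes on $E_i$. In general, take smooth $u_j\downarrow u$. Then $\int q_i\,\MA(u_j)\to\int q_i\,\MA(u)$ by \cite[Theorem III.4.5]{Dem}. Hence $q_i$ is uniformly integrable for the measures $\MA_v(u_j)\leq C\,\MA(u_j)$, and the identity passes to the limit.
\end{proof}

\section{The weighted Mabuchi energy in families}\label{sec3}

From now on $\X$ is a klt model and $\X'$ is a model which agrees with it off $0$. Let $t$ be a local parameter at $0$, and put $r=-\log|t|^2$. Let $R_m$ be the stalk at $0$ of the direct image of $m\LL$. It is a free $\mathcal O_{C,0}$-module, of rank $N_m$. Put $R=\bigoplus R_m$ and $\bR=R/tR$, and define $R'$ and $\bR'$ in the same way. After passing to a multiple, $R$ and $R'$ are generated in degree one, and for $m\geq1$
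\[
\bR_m=H^0(X_0,mL_0),\qquad \bR'_m=H^0(X_0',mL_0').
\]

A \emph{Fubini--Study metric} on $\LL$ is a metric $\log\sum|e_i|^2$, defined near $X_0$ by a basis $(e_i)$ of $R_1$ made of $\T$-eigenvectors. Every Fubini--Study metric on $L_0$ extends to one on $\LL$. We fix such metrics $\phi$ on $\LL$ and $\phi'$ on $\LL'$. We also fix a smooth metric on $K_\X$ near $X_0$. Through $dt$, it induces adapted measures $\mu_t$ on the fibres. On $X_t$ we define $\M_{v,w}$ using $\phi_t$ and $\mu_t$.

\begin{lem}\label{lem-fibre}
\begin{enumerate}
\item If $f$ is a bounded measurable function near $X_0$ which is continuous at the points of $X_0^{\rm reg}$, then $\int_{X_t}f\,d\mu_t\to\int_{X_0}f\,d\mu_0$.
\item If $\Psi$ is a smooth psh metric on $\LL$ near $X_0$, then each term of $\M_{v,w}(\Psi_t)$ is continuous at $t=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair $(\X,X_0)$ is plt near $X_0$. On a log resolution, all exceptional divisors therefore have discrepancy $a_i>-1$. We use a partition of unity and adapted coordinates $z_0,\dots,z_n$.

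In a chart where the strict transform of $X_0$ is $\{z_0=0\}$, we have $t=z_0\prod_{i\geq1}z_i^{b_i}$. The measure $\mu_t$ is a smooth multiple of $\prod_{i\geq1}|z_i|^{2a_i}\,dV(z_1,\dots,z_n)$, so dominated convergence applies.

In the other charts $t=\prod_{i\geq 0} z_i^{b_i}$ with, say, $b_0>0$. For small $\epsilon>0$,
\[
\mu_t\leq C|z_0|^{2(a_0+1)}\prod_{i\geq1}|z_i|^{2a_i}dV\leq C|t|^{2\epsilon}\prod_{i\geq1}|z_i|^{2(a_i-\epsilon b_i)}dV,
\]
and the mass tends to zero.

(ii) The energies are fibre integrals of smooth forms, so they are continuous. For local embedding coordinates $x_j$, a suitable power of $dx_{j_1}\wedge\dots\wedge dx_{j_n}\wedge dt$ is a holomorphic multiple of a local generator of the same power of $K_\X$, by normality. Thus the density of $\MA_v(\Psi_t)$ with respect to $\mu_t$ is uniformly bounded, and (i) applies to the entropy.
\end{proof}

The next lemma is an elementary case of the semicontinuity theorem of Pan--T\^o--Trusiani \cite{PTT}, with weights added.

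\begin{lem}\label{lem-lsc}
Let $t_j\to0$. Let $u_j$ and $u$ be psh metrics on $L_{t_j}$ and $L_0$, all within $B$ of $\phi$, with $\limsup\E(u_j,\phi_{t_j})\leq\E(u,\phi_0)$. Suppose that for every $\epsilon>0$ there is a smooth psh metric $\Psi$ on $\LL$ near $X_0$ such that
\[
|\Psi-\phi|\leq B,\qquad\Psi_0\leq u,\qquad\E(u,\Psi_0)<\epsilon,\qquad\Psi_{t_j}\leq u_j\ \text{ for large }j .
\]
Then $\E(u_j,\phi_{t_j})\to\E(u,\phi_0)$ and $\M_{v,w}(u)\leq\liminf\M_{v,w}(u_j)$.
\end{lem}

\begin{proof}
We have $\E(u_j,\phi_{t_j})\geq\E(\Psi_{t_j},\phi_{t_j})\to\E(\Psi_0,\phi_0)$. This gives the first claim, and also $\limsup\E(u_j,\Psi_{t_j})\leq\epsilon$.

Let $G$ be one of the functionals $\E_w(\cdot,\phi)$, $\E_v^\theta(\cdot,\phi)$ and $\int f\,\MA_v(\cdot)$, where $f$ is smooth and invariant on $\X$. Then $G(\Psi_{t_j})\to G(\Psi_0)$. By \eqref{ibp}, Lemma~\ref{lem-comp} applies to $G$ for the pairs $\Psi_{t_j}\leq u_j$ and $\Psi_0\leq u$, with a constant independent of $j$ and $\epsilon$. Hence $\limsup|G(u_j)-G(u)|\leq C(\epsilon+\sqrt\epsilon)$, and so $G(u_j)\to G(u)$. The entropy is handled by \eqref{gibbs} and Lemma~\ref{lem-fibre}(i).
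\end{proof}

We measure the difference between the two models by
\[
\delta^-_{v,w}(\X,\X')=\liminf_{t\to0}\frac{\M_{v,w}(\phi'_t,\phi_t)}r,\qquad
\delta^+_{v,w}(\X,\X')=\limsup_{t\to0}\frac{\M_{v,w}(\phi'_t,\phi_t)}r .
\]
By Lemma~\ref{lem-fibre}(ii), these do not depend on $\phi$. If $\X'$ is also klt, then
\begin{equation}\label{anti}
\delta^+_{v,w}(\X,\X')=-\delta^-_{v,w}(\X',\X).
\end{equation}

Next we recall the filtrations of \cite[\S5]{BX}. The modules $R_m$ and $R'_m$ are lattices in the same vector space over $\C(C)$. For $\lambda\in\Z$, let $F^\lambda\bR_m$ be the image of $R_m\cap t^\lambda R'_m$, and let $F'^\lambda\bR'_m$ be the image of $R'_m\cap t^\lambda R_m$. These filtrations are multiplicative and $\T$-invariant.

Choose a basis $(e_i)$ of $R_m$ such that $(t^{-\lambda_i}e_i)$ is a basis of $R'_m$. Then the jumps of $F$ are the $\lambda_i$, and those of $F'$ are the $-\lambda_i$. Multiplication by $t^{-\lambda}$ gives isomorphisms
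\begin{equation}\label{gr}
\gr_F^\lambda\bR_m\simeq\gr_{F'}^{-\lambda}\bR'_m,
\end{equation}
compatible with products. Generation in degree one gives a constant $a$ with $|\lambda_i|\leq am$, and $|\phi_t'-\phi_t|\leq ar+O(1)$.

For large $m$ we have $\sum\lambda_i=\chi(\X',m\LL')-\chi(\X,m\LL)$. The Riemann--Roch theorem on normal varieties \cite[Appendix A]{BHJ} therefore gives
\begin{equation}\label{RR}
\frac{\sum_i\lambda_i}{mN_m}=\vol(F)-\frac{\DF(F)}{2m}+O(m^{-2}),
\end{equation}
where, as observed in \cite{Hat},
\[
\vol(F)=\frac{\LL'^{n+1}-\LL^{n+1}}{(n+1)V},\qquad\DF(F)=\CM(\X',\LL')-\CM(\X,\LL).
\]

The following asymptotics are of a familiar type; compare \cite{BHJ19} for test configurations.

\begin{lem}\label{lem-asymp}
We have $\E(\phi'_t,\phi_t)=\vol(F)\,r+O(1)$ and $\delta^+_\one(\X,\X')\leq\DF(F)$.
\end{lem}

\begin{proof}
Let $p:Y\to\X$ and $q:Y\to\X'$ be a common log resolution. Let $G$ be a combination of exceptional divisors and components of $Y_0$, and let $G_0$ be its part supported in $Y_0$. Let $\beta$ be a smooth closed $(n,n)$-form near $Y_0$. We claim that, for any smooth metric on $\mathcal O(G)$,
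\begin{equation}\label{green}
-\int_{Y_t}\log|s_G|^2\,\beta=(G_0\cdot\beta)\,r+O(1).
\end{equation}
The left-hand side is continuous for small $t\neq0$. By the Poincar\'e--Lelong formula, its $dd^c$ is $-(G_0\cdot\beta)\delta_0$ plus push-forwards of smooth top-degree forms on $Y$ and on the horizontal components of $G$. Such a push-forward gives mass $O(\varrho^\epsilon)$ to every disc of radius $\varrho$ near $0$, for some $\epsilon>0$. Its potential is thus continuous, and the claim follows.

On $Y$ we have $\LL'-\LL=\mathcal O(D)$ with $D$ supported in $Y_0$, and $\phi'-\phi=-\log|s_D|^2$. Then \eqref{green} gives the first assertion, together with
\[
\E^\theta(\phi'_t,\phi_t)=V^{-1}\,p^*K_\X\cdot(\LL'^n-\LL^n)\,r+O(1).
\]

Let $\nu$ be a smooth volume form on $Y$, with induced forms $\nu_t$ on the fibres. Put $G=K_Y-p^*K_\X$ near $Y_0$, so that $\mu_t=|s_G|^2\nu_t$ for a suitable metric. Since $\phi'$ is smooth on $Y$, we have $\MA(\phi'_t)\leq C\nu_t$. Therefore
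\[
\Ent(\MA(\phi'_t)|\mu_t)\leq C-\int_{Y_t}\log|s_G|^2\,\MA(\phi'_t)=V^{-1}(G_0\cdot\LL'^n)\,r+O(1).
\]
All components of $G$ are $p$-exceptional, and the horizontal ones are also $q$-exceptional. Hence $G_0\cdot\LL'^n=G\cdot(\LL'^n-\LL^n)$. The entropy of $\MA(\phi_t)$ is bounded by Lemma~\ref{lem-fibre}. Summing up,
\[
\delta^+_\one(\X,\X')\leq V^{-1}K_Y\cdot(\LL'^n-\LL^n)+\bar S\,\vol(F)=\DF(F).\qedhere
\]
\end{proof}

\section{Convexity and the limit ray}\label{sec4}

We use a version of the ray attached to a filtration by Phong--Sturm \cite{PS} and Ross--Witt Nystr\"om \cite{RWN}. Let $\mathcal F$ be a $\T$-invariant multiplicative filtration of $\bR$ with the same jumps as $F$, and let $\phi$ be a Fubini--Study metric on $L_0$. For $s\geq0$, let $\PP_s$ be the set of metrics
\begin{equation}\label{adm}
\psi=\frac1m\log\sum_ie^{\lambda_is}|e_i|^2,
\end{equation}
where $m\geq1$ and the $e_i\in\mathcal F^{\lambda_i}\bR_m$ are finitely many $\T$-eigenvectors without common zero, such that $\sum|e_i|^2_{m\phi}<1$ on $X_0$. We define
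\[
\ell_s=\ell_s(\mathcal F,\phi)=\Big(\sup_{\psi\in\PP_s}\psi\Big)^*.
\]
This is a $\T$-invariant psh metric with $|\ell_s-\phi|\leq as$.

We shall use the theorem of Berman--Boucksom \cite[Theorem A]{BBo}, applied on a resolution of $X_0$. If $\chi$ is a continuous psh metric on $L_0$ and $\mathbb B(m\chi)\subset\bR_m$ is the unit ball of its sup-norm, then
\begin{equation}\label{balls}
\E(\chi,\phi)=\lim_{m\to\infty}\frac1{mN_m}\log\frac{\vol\,\mathbb B(m\chi)}{\vol\,\mathbb B(m\phi)} .
\end{equation}

\begin{lem}\label{lem-ray}
\begin{enumerate}
\item For every $\epsilon>0$ there is $\psi\in\PP_s$ such that $\psi\geq\phi-as-1$ and $\E(\ell_s,\psi)<\epsilon$.
\item $\E(\ell_s,\phi)\geq s\,\vol(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By expanding powers of the sum in \eqref{adm}, we can write any $\psi_1,\psi_2\in\PP_s$ with the same, arbitrarily large, $m$. Then $\frac1m\log\frac12(e^{m\psi_1}+e^{m\psi_2})$ lies in $\PP_s$ and is at least $\max(\psi_1,\psi_2)-\frac{\log2}m$. Also $\phi-as-\frac12\in\PP_s$. The claim follows from Choquet's lemma and the continuity of $\E$ along increasing sequences.

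(ii) John's theorem gives a $\T$-invariant Hermitian norm on $\bR_m$ with
\[
\sup|e|_{m\phi}\leq\|e\|\leq N_m\sup|e|_{m\phi}.
\]
Take an orthonormal basis $(e_i)$ of eigenvectors adapted to $\mathcal F$, with jumps $\lambda_i$. Then $\sum|e_i|^2_{m\phi}\leq1$, so the metric \eqref{adm} is at most $\ell_s$. If $\chi\geq\ell_s$ is smooth and psh, it follows that $\mathbb B(m\chi)$ contains the ellipsoid $\{\sum c_ie_i:\sum e^{-\lambda_is}|c_i|^2\leq1\}$. The volume of this ellipsoid is at least $e^{s\sum\lambda_i}N_m^{-2N_m}\vol\,\mathbb B(m\phi)$. By \eqref{RR} and \eqref{balls}, $\E(\chi,\phi)\geq s\,\vol(F)$. Now let $\chi$ decrease to $\ell_s$.
\end{proof}

Coercivity concerns only $\HH$-invariant metrics, so we also need an invariant version of $F$. It is the initial filtration, as in \cite{Sze,CoS}. Let $\HH\supset\T$ be a compact torus acting on $(X_0,L_0)$. Order its character lattice $\Lambda$ lexicographically, and write $\bR_m=\bigoplus_{\alpha\in\Lambda}\bR_{m,\alpha}$. Let $F_\HH^\lambda\bR_{m,\alpha}$ be the space of $\alpha$-components of the elements of
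\[
F^\lambda\bR_m\cap\bigoplus_{\beta\geq\alpha}\bR_{m,\beta}.
\]
Summing over $\alpha$ defines an $\HH$-invariant multiplicative filtration $F_\HH$, with the same jumps as $F$. Choose $\tau_j\in\HH^\C$ with $\tau_j^{\beta-\alpha}\to0$ whenever $\beta>\alpha$. Then $\tau_jF^\lambda\bR_m\to F_\HH^\lambda\bR_m$ in the Grassmannian, for all $m$ and $\lambda$.

\begin{prop}\label{prop-ray}
Let $\phi$ be any Fubini--Study metric on $L_0$, and let $\ell_s$ be $\ell_s(F,\phi)$ or $\ell_s(F_\HH,\phi)$. For $s>0$ and all weights $v>0$ and $w$,
\[
\E(\ell_s,\phi)=s\,\vol(F),\qquad\M_{v,w}(\ell_s,\phi)\leq s\,\delta^-_{v,w}(\X,\X').
\]
\end{prop}

\begin{proof}
We start with $F$. Extend $\phi$ to $\LL$, and let $(u^t_\sigma)_{\sigma\in[0,r]}$ be the weak geodesic on $X_t$ from $\phi_t$ to $\phi'_t$. Fix $s$. For small $t$ we have $|u_s^t-\phi_t|\leq(a+1)s$. By Lemmas~\ref{lem-asymp} and \ref{lem-ray}(ii),
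\[
\E(u_s^t,\phi_t)=\frac sr\,\E(\phi'_t,\phi_t)\longrightarrow s\,\vol(F)\leq\E(\ell_s,\phi_0).
\]

Take $\psi$ as in Lemma~\ref{lem-ray}(i). Lift its sections to eigenvectors $\tilde e_i\in R_m\cap t^{\lambda_i}R'_m$, and put
\[
\Psi^\sigma=\frac1m\log\sum_ie^{\lambda_i\sigma}|\tilde e_i|^2 .
\]
These are smooth psh metrics near $X_0$, and they form a subgeodesic on each fibre. There is $\eta>0$ such that $\Psi^0\leq\phi-\eta$ near $X_0$. On $X_t$ we have $e^{\lambda_ir}|\tilde e_i|^2=|t^{-\lambda_i}\tilde e_i|^2$, and $t^{-\lambda_i}\tilde e_i\in R'_m$. Hence $\Psi^r_t\leq\phi'_t+C$ with $C$ independent of $t$. By the maximality of the geodesic,
\[
\Psi_t^s+\eta-(C+\eta)\frac sr\leq u^t_s .
\]
Thus $\Psi^s_t\leq u_s^t$ for small $t$, while $\Psi^s_0=\psi$.

So Lemma~\ref{lem-lsc} applies along every sequence $t_j\to0$, and it gives the formula for $\E$. Together with Lemma~\ref{lem-fibre}(ii) and Proposition~\ref{prop-conv}, it also gives
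\[
\M_{v,w}(\ell_s,\phi_0)\leq\liminf_{t\to0}\M_{v,w}(u^t_s,\phi_t)\leq s\,\delta^-_{v,w}(\X,\X').
\]

We turn to $F_\HH$. Apply what we have just proved to the Fubini--Study metric $\tau_j^{-1}\phi$, and transport the result by $\tau_j$. Since $\delta^-_{v,w}$ does not depend on the metric, both assertions hold for $u_j=\ell_s(\tau_jF,\phi)$. Let $\psi$ be given by Lemma~\ref{lem-ray}(i) for $F_\HH$. Its sections are limits of $\T$-eigenvectors in $\tau_jF^{\lambda_i}\bR_m$. Hence, for each $\epsilon>0$, we have $\psi-\epsilon\leq u_j$ for large $j$. Lemma~\ref{lem-lsc}, applied to the constant family $X_0\times C$, concludes the proof.
\end{proof}

From now on $\phi=\log\sum|e_i|^2$ is defined by a basis of $\bR_1$ with $e_i\in\bR_{1,\alpha_i}$, so that it is $\HH$-invariant. For a linear function $\xi:\Z\times\Lambda\to\R$ put
\[
\phi^\xi=\log\sum e^{\xi(1,\alpha_i)}|e_i|^2,\qquad\Fut_{v,w}(\xi)=\M_{v,w}(\phi^\xi,\phi).
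\]
The metric $\phi^\xi$ is the image of $\phi$ under the element of $\C^*\times\HH^\C$ which acts on $\bR_{m,\alpha}$ by $e^{\xi(m,\alpha)/2}$. By the invariance of $\M_{v,w}(\cdot,\cdot)$, the function $\Fut_{v,w}$ is linear. It therefore vanishes if $\M_{v,w}$ is bounded below on $\HH$-invariant metrics.

Define $\vol(\xi)$ and $\DF(\xi)$ by the expansion \eqref{RR}, with $\sum_\alpha\xi(m,\alpha)\dim\bR_{m,\alpha}$ in place of $\sum\lambda_i$. Both are linear in $\xi$, and $\E(\phi^\xi,\phi)=\vol(\xi)$ by \eqref{balls}. We also have the classical identity
\begin{equation}\label{fut}
\Fut_\one(\xi)=\DF(\xi).
\end{equation}
Indeed, for integral $\xi$, apply Lemma~\ref{lem-asymp} to $X_0\times\mathbb P^1$ and the product test configuration of $\xi$, for which $\phi'_t=\phi^{r\xi}$. This gives $\Fut_\one(\xi)\leq\DF(\xi)$, and the same holds for $-\xi$.

We write $F_\HH\leq\xi$ if $F_\HH^\lambda\bR_{m,\alpha}=0$ whenever $\lambda>\xi(m,\alpha)$.

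\begin{lem}\label{lem-prod}
Suppose that $(X_0,L_0)$ is $(v,w)$-coercive with torus $\HH$, and that $\delta^-_{v,w}(\X,\X')\leq0$. Then there is a linear function $\xi$ such that
\[
F_\HH\leq\xi,\qquad\vol(\xi)=\vol(F),\qquad\ell_s(F_\HH,\phi)=\phi^{s\xi}\quad\text{for all }s .
\]
\end{lem}

\begin{proof}
The metrics $\ell_s=\ell_s(F_\HH,\phi)$ are $\HH$-invariant, and $\M_{v,w}(\ell_s)$ is bounded above by Proposition~\ref{prop-ray}. By coercivity there are $\xi_s$ such that
\[
\int(\ell_s-\phi^{\xi_s})\,\MA(\phi^{\xi_s})-\E(\ell_s,\phi^{\xi_s})\leq C .
\]
Adding a multiple of $m$ to $\xi_s(m,\alpha)$ does not change the left-hand side. So we may assume that $\vol(\xi_s)=s\,\vol(F)$, that is, $\E(\ell_s,\phi^{\xi_s})=0$.

Let $0\neq e\in F_\HH^\lambda\bR_{m,\alpha}$. The definition of $\ell_s$ gives $\log|e|^2+\lambda s\leq m\ell_s+C_e$, with $C_e$ independent of $s$. By equivariance,
\[
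\int\log|e|^2_{m\phi^{\xi_s}}\,\MA(\phi^{\xi_s})=\int\log|e|^2_{m\phi}\,\MA(\phi)-\xi_s(m,\alpha).
\]
Integrating the previous inequality against $\MA(\phi^{\xi_s})$, we obtain
\begin{equation}\label{lin}
\lambda s\leq\xi_s(m,\alpha)+C'_e .
\end{equation}

In particular, the numbers $\xi_s(1,\alpha_i)/s$ are bounded below as $s\to\infty$. Now $\vol(\xi)=\xi(1,b)$, where $b$ is the barycentre of the Duistermaat--Heckman measure of $\HH$. It lies in the relative interior of the convex hull of the $\alpha_i$. Since $\vol(\xi_s/s)$ is constant, the numbers $\xi_s(1,\alpha_i)/s$ are bounded. Along a subsequence, $\xi_s/s$ converges on all the weights of $\bR$ to a linear function $\xi$. Then $\vol(\xi)=\vol(F)$, and $F_\HH\leq\xi$ by \eqref{lin}.

Finally, let $\psi\in\PP_s$ be as in \eqref{adm}, and write $e_i=\sum_\alpha e_{i,\alpha}$. Only weights with $\xi(m,\alpha)\geq\lambda_i$ occur. Hence the sections
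\[
e_i(z)=\sum_\alpha e^{z(\lambda_i-\xi(m,\alpha))/2}e_{i,\alpha}
\]
are holomorphic in $z$ and bounded for $\mathrm{Re}\,z\geq0$. On the imaginary axis we have $\sum|e_i(z)|^2_{m\phi}\leq1$, because $\phi$ is $\HH$-invariant. By the Phragm\'en--Lindel\"of principle the same bound holds at $z=s$, which means that $\psi\leq\phi^{s\xi}$. Thus $\ell_s\leq\phi^{s\xi}$. The two metrics have the same energy, so they are equal.
\end{proof}

\section{From the ray to a test configuration}\label{sec5}

The ray does not see changes of order $o(m)$ in the jumps of a filtration, and such changes can destroy the associated graded ring. The following algebraic statement shows that the second term in \eqref{RR} rules them out.

\begin{prop}\label{prop-alg}
Suppose that $F_\HH\leq\xi$, $\vol(F)=\vol(\xi)$ and $\DF(F)\leq\DF(\xi)$. Then:
\begin{enumerate}
\item all jumps of $F_\HH$ on $\bR_{m,\alpha}$ equal $\xi(m,\alpha)$, and $\bR'$ is a domain;
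\item there is a $\T$-equivariant test configuration for $(X_0',L_0')$ with central fibre $(X_0,L_0)$. It is induced by a one-parameter subgroup of $\mathrm{GL}(\bR_1')$, which acts on the central fibre through $\C^*\times\HH^\C$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: almost all jumps are maximal.} Take a basis of $\bR_m$ made of $\HH$-eigenvectors and adapted to $F_\HH$, with weights $\alpha_i$ and jumps $\lambda_i$. Put
\[
d_m=\sum_i\big(\xi(m,\alpha_i)-\lambda_i\big).
\]
Every term is nonnegative. By \eqref{RR}, $d_m=\frac12(\DF(F)-\DF(\xi))N_m+O(m^{n-1})$. Hence $d_m=O(m^{n-1})$.

Suppose that $\bR_{m_0,\alpha_0}\neq0$ and that $\xi(m_0,\alpha_0)$ is at distance $d>0$ from $\Z$. For every $\alpha$, the distances of $\xi(m,\alpha)$ and $\xi(m+m_0,\alpha+\alpha_0)$ to $\Z$ add up to at least $d$. Since $\bR$ is a domain, $\dim\bR_{m+m_0,\alpha+\alpha_0}\geq\dim\bR_{m,\alpha}$. Therefore $d_m+d_{m+m_0}\geq dN_m$, which is impossible. So $\xi$ takes integer values on the weights of $\bR$.

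The subring
\[
A=\bigoplus_{m,\alpha}F_\HH^{\xi(m,\alpha)}\bR_{m,\alpha}\subset\bR
\]
then satisfies $N_m-\dim A_m\leq d_m=O(m^{n-1})$. Because $F_\HH\leq\xi$, it is also a subring of $Q=\gr_{F_\HH}\bR$.

\smallskip
\emph{Step 2: a filtration of $\bR'$.} Order $\Gamma=\Z\times\Lambda$ lexicographically. We refine $F'$ to a decreasing $\Gamma$-filtration. Its step of index $(-\lambda,\alpha)$ consists of the elements of $F'^{-\lambda}\bR'_m$ whose class corresponds, under \eqref{gr}, to the class of an element of $F^\lambda\bR_m\cap\bigoplus_{\beta\geq\alpha}\bR_{m,\beta}$. This filtration is multiplicative and $\T$-invariant. Its graded piece of index $(-\lambda,\alpha)$ is $\gr^\lambda_{F_\HH}\bR_{m,\alpha}$, so its graded ring is $Q$.

For $0\neq x\in\bR'_m$, let $\nu(x)\in\Gamma$ be its order and $\ini(x)\in Q$ its initial term. Call $x$ \emph{good} if $\ini(x)\in A$. As $A$ is a domain, a product of good elements is good, their orders add, and their initial terms multiply. Let $W_k\subset\bR'_k$ be spanned by lifts of a $\Gamma$-homogeneous basis of $A_k$. Its codimension is $O(k^{n-1})$, and all its nonzero elements are good.

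\smallskip
\emph{Step 3: a valuation on $\bR'$.} Let $0\neq x\in\bR'_m$. Since $\X'$ is normal, $X_0'$ has no embedded components, and so the support of $x$ contains a component of $X_0'$. The annihilator of $x$ in $\bR'_k$ vanishes on that component. Hence it has codimension at least $ck^n$, for some $c>0$. On the other hand, $\{y\in W_k:xy\in W_{k+m}\}$ has codimension $O(k^{n-1})$ in $\bR'_k$. So there is a good $y$ such that $xy$ is good. It follows that $\bR'$ is a domain. Put
\[
\val(x)=\nu(xy)-\nu(y)\geq\nu(x),\qquad\iota(x)=\frac{\ini(xy)}{\ini(y)}\in\mathrm{Frac}(\bR).
\]
These do not depend on $y$, as one sees from $(xy)y'=(xy')y$. Moreover $\val$ is additive on products, and $\iota$ is multiplicative.

For a fixed $m$, the same dimension count gives one nonzero $y\in W_k$ with $y\bR'_m\subset W_{k+m}$. Thus, on $\bR'_m$, $\val$ is a shift of the pull-back of $\nu$ under the injection $x\mapsto xy$. It follows that $\val$ is a valuation, and that $\iota$ identifies $\gr_\val\bR'$ with a graded subring $B\subset\mathrm{Frac}(\bR)$. This ring contains $A$ and has $\dim B_m=N_m$. Its elements of degree $m$ and $\HH$-weight $\alpha$ have value $(-\xi(m,\alpha),\alpha)$.

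\smallskip
\emph{Step 4: $B=\bR$.} An element $b\in B_m$ is a rational section of $mL_0$. Suppose that it has a pole along a prime divisor $Z\subset X_0$. Consider
\[
U_k=\{y\in A_k:\ b^ky\in A_{k+km}\}.
\]
We have $b^kA_k\subset B_{k+km}$, and $A_{k+km}$ has codimension $O(k^{n-1})$ in $B_{k+km}$. Hence $U_k$ has codimension $O(k^{n-1})$ in $\bR_k$.

But the elements of $U_k$ vanish to order at least $k$ along $Z$, and hence at a general point of $Z$, which is a smooth point of $X_0$. Since $L_0$ is very ample, this imposes $\binom{n+k-1}n$ independent conditions on $\bR_k$, a contradiction. So $b$ has no poles, and $b\in\bR_m$ because $X_0$ is normal. Comparing dimensions, we get $B=\bR$.

On $\bR'_m$, the jumps of the first component of $\val$ therefore add up to $-\sum\xi(m,\alpha_i)$. Those of the first component of $\nu$ add up to $-\sum\lambda_i$. Since $\val\geq\nu$, we obtain $d_m\leq0$, and so $d_m=0$. This proves (i), and shows that $\gr_\nu\bR'=Q=A=\bR$.

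\smallskip
\emph{Step 5: the test configuration.} This step is the usual Gr\"obner argument (compare \cite{And}). Choose $\T$-eigenvectors $x_i\in\bR'_1$ whose initial terms form a basis of $\bR_1$ made of $\HH$-eigenvectors. Let $I'$ be the ideal of relations among the $x_i$, and $I$ the ideal of relations among the $\ini(x_i)$. Give the $i$-th variable the value $\nu(x_i)$.

The ideal $I$ is generated by finitely many polynomials $f_j$, homogeneous for both the degree and the value. Since $\gr_\nu\bR'=\bR$ is generated by the $\ini(x_i)$, each $f_j$ is congruent modulo $I'$ to a combination of monomials of the same degree and of strictly larger value. Choose a linear map $h:\Gamma\to\Z$ which preserves these finitely many strict inequalities.

For the weights $h(\nu(x_i))$, the ideal of lowest-weight terms of $I'$ contains $I$. The two ideals have the same Hilbert function, so they are equal. The one-parameter subgroup with these weights commutes with $\T$ and degenerates $X_0'$ to $X_0$. Its weights $h(-\xi(1,\alpha),\alpha)$ are affine in $\alpha$. After multiplying $h$ by a positive integer, it thus acts on $X_0$ through $\C^*\times\HH^\C$.
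\end{proof}

\section{Uniqueness of polystable limits}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We first apply Proposition~\ref{prop-ray} with the two models exchanged, using a torus $\HH'$ for which $X_0'$ is semistable. It gives $\HH'$-invariant metrics $\ell'_s$ on $L_0'$ with
\[
J(\ell'_s)\leq2as,\qquad\M_{v,w}(\ell'_s,\phi'_0)\leq s\,\delta^-_{v,w}(\X',\X).
\]
Semistability yields $\delta^-_{v,w}(\X',\X)\geq0$. By \eqref{anti},
\[
\delta^+_{v,w}(\X,\X')\leq0 .
\]
Let $\HH$ be a torus for which $X_0$ is coercive. Lemma~\ref{lem-prod} now provides $\xi$ with $F_\HH\leq\xi$, $\vol(\xi)=\vol(F)$ and $\ell_s(F_\HH,\phi)=\phi^{s\xi}$.

This ray does not depend on the weights, while Proposition~\ref{prop-ray} holds for all of them. Choose $0<c<\inf v$ and put $(v_2,w_2)=(v-c,\,w-c\bar S)$. Then $v_2>0$, and therefore
\[
\Fut_\one(\xi)\leq\delta^-_\one(\X,\X'),\qquad\Fut_{v_2,w_2}(\xi)\leq\delta^-_{v_2,w_2}(\X,\X').
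\]
Using \eqref{add} twice, and $\Fut_{v,w}=0$, we get
\[
c\,\delta^+_\one(\X,\X')+\Fut_{v_2,w_2}(\xi)\leq\delta^+_{v,w}(\X,\X')\leq0=c\,\Fut_\one(\xi)+\Fut_{v_2,w_2}(\xi).
\]
Hence $\delta^+_\one(\X,\X')\leq\Fut_\one(\xi)=\DF(\xi)$, by \eqref{fut}.

Lemma~\ref{lem-asymp}, with the models exchanged, gives $\delta^-_\one(\X',\X)\leq-\DF(F)$. By \eqref{anti},
\[
\DF(F)\leq\delta^+_\one(\X,\X')\leq\DF(\xi).
\]
The theorem follows from Proposition~\ref{prop-alg}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
A coercive variety is semistable, so Theorem~\ref{thm1} applies in both directions. Identify the isomorphic $\T$-modules $\bR_1$ and $\bR'_1$, and let $G$ be the centralizer of $\T$ in their general linear group. By Proposition~\ref{prop-alg}(ii), each of the Hilbert points of $X_0$ and $X_0'$ lies in the closure of the $G$-orbit of the other. Orbits are locally closed, so the two orbits coincide.
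\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
A $(v,w)$-cscK metric with such a weight $w$ is weighted extremal. It is invariant under a maximal torus containing $\T$ \cite[Corollary B.1]{Lah19}, and $\M_{v,w}$ is coercive modulo the complexification of this torus \cite[Theorem 1.1]{AJL}. By Theorem~\ref{thm1}, $X_0'$ is the general fibre of a flat projective family with a smooth fibre, so it is smooth. The last assertion follows from Corollary~\ref{cor1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Lemma~\ref{lem-asymp} and the hypothesis, $\delta^-_\one(\X,\X')\leq\DF(F)\leq0$. Let $\xi$ be given by Lemma~\ref{lem-prod}. By coercivity and \eqref{fut}, $\DF$ vanishes on all linear functions on $\Z\times\Lambda$. Thus $\DF(F)\leq\DF(\xi)$, and Proposition~\ref{prop-alg} applies.

Part (i) of that proposition gives $\DF(F)=\DF(\xi)=0$, which is the equality of the CM degrees. It also shows that $X_0'$ is reduced and irreducible. Part (ii) gives the test configuration. Its Donaldson--Futaki invariant is the value of $\DF$ on a one-parameter subgroup of $\C^*\times\HH^\C$, so it is zero. The test configuration is normal, since its central fibre is. If $(X_0',L_0')$ is K-polystable, it is therefore a product.
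\end{proof}

\begin{rem}
Under the hypotheses of either theorem, we have shown that the ring $\gr_F\bR\simeq\gr_{F'}\bR'$ carries a filtration, finite in each degree, whose graded ring is $\bR$. It is therefore a finitely generated domain. Thus the filtrations $F$ and $F'$ are finitely generated, and they define test configurations for $X_0$ and $X_0'$ with a common central fibre. For Fano varieties this finite generation is the main step of \cite{BX}. If $\HH$ is trivial, then $\xi$ is an integer multiple $km$ of $m$ and $R'_m=t^{-km}R_m$. In that case the isomorphism between the two models extends over $0$.
\end{rem}

\end{document}
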